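\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ev}{\operatorname{ev}}

\title[$\A^1$-curves on log Calabi--Yau pairs]{Existence of $\A^1$-curves on log Calabi--Yau pairs and a characterization of toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, in every dimension, the simple normal crossing log Calabi--Yau pairs on which no rational curve meets the boundary in exactly one point. Up to a finite \'etale cover, the interior of such a pair is a torus bundle over a compact Calabi--Yau manifold. In particular, a pair that is rationally connected, has maximal boundary, or has affine interior carries such a curve unless it is toric. These curves are the algebraic disks from which instanton corrections are built.
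\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Overview}

Mori's theorem \cite{Mori} produces rational curves on a projective manifold whose canonical class is not nef. When the canonical class is trivial, it is conjectured that rational curves exist unless the manifold is a finite \'etale quotient of an abelian variety. This is known for surfaces \cite{MoriMukai} and in special cases in higher dimension, for instance for threefolds of large Picard number \cite{HBW}. It is open in general.

There is a parallel question for a pair $(X,D)$. The role of rational curves is then played by \emph{$\A^1$-curves}, which are the maps $f:\PP^1\to X$ for which $f^{-1}(D)$ is a single point. When $K_X+D$ is not nef, existence results were obtained by Keel--McKernan \cite{KM}, Q.~Chen--Zhu \cite{QCZ}, Lu--Zhang \cite{LZ} and Svaldi \cite{Svaldi}. In the last two works the curve is allowed to lie in a boundary stratum. Recent analytic constructions of rational curves also start from a negativity assumption, see \cite{LSWZ}.

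Less is known for log Calabi--Yau pairs, where $K_X+D\sim 0$. For surfaces the classification can be used. X.~Chen--Zhu \cite{XCZ} studied $\A^1$-curves on log K3 surfaces, and the toric models of Gross--Hacking--Keel \cite{GHK} exhibit such curves on every non-toric Looijenga pair. In higher dimension they are visible on pairs obtained by blowing up hypersurfaces in the boundary of a toric variety \cite{AG}. However, even a threefold with maximal boundary need not have a toric model \cite{Kaloghiros}.

\subsection{Motivation}

In the Strominger--Yau--Zaslow picture \cite{SYZ}, the mirror of $U=X\setminus D$ is a dual torus fibration corrected by holomorphic disks in $U$, see Auroux \cite{Auroux}. For toric Calabi--Yau manifolds and orbifolds the corrections were computed in \cite{CLL} and \cite{CCLT}. You \cite{You} proved that these disk counts are relative Gromov--Witten invariants with one relative marking, and proposed such invariants as a tool for constructing mirrors in general.

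For a log Calabi--Yau pair, the algebraic counterparts of the disks in $U$ are the $\A^1$-curves. Their counts define the wall functions of \cite{GHK} and, together with their punctured degenerations, those of Gross--Siebert \cite{GS}. See \cite{KY}, \cite{Budur} and \cite{vGS} for related constructions and computations. These constructions do not tell us whether a given pair has any $\A^1$-curve. A toric pair has none, and its mirror needs no correction. Our aim is to find all the other pairs that have none.

\subsection{Main results}

A \emph{log Calabi--Yau pair} consists of a smooth connected complex projective variety $X$ and a reduced simple normal crossing divisor $D$ with $K_X+D\sim 0$. Its \emph{interior} is $U=X\setminus D$. A \emph{cover} $(X',D')$ is a connected finite \'etale cover of the projective variety $X$, together with the preimage of $D$. Let $n=\dim X$, and let $r$ be the largest number of components of $D$ that have a common point. The boundary is \emph{maximal} if $r=n$.

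\begin{theorem}[=Theorem \ref{thm:classification}]\label{intro:classification}
A log Calabi--Yau pair has no $\A^1$-curve if and only if it has a cover whose interior is a principal $(\C^*)^r$-bundle $P\to Y$, where $Y$ is a projective manifold with trivial canonical bundle and $g^*P$ is trivial for every morphism $g:\PP^1\to Y$.
\end{theorem}

No positivity of $D$ is assumed, and the statement does not depend on the conjecture for compact manifolds. Under a mild hypothesis we can also say in which classes the curves occur.

\begin{theorem}[=Theorem \ref{thm:minimal}]
Suppose that $D\neq 0$ and that no cover of $(X,D)$ admits a non-trivial $\C^*$-action. Among the rational curves that meet both $U$ and $D$, choose one of least degree for an ample divisor. Then its homology class is represented by an $\A^1$-curve.
\end{theorem}

Rational curves that meet $D$ in at most one point never cover $U$. The largest subvariety that a family of them can cover is a divisor, and we call such a divisor \emph{ruled}. Here complete rational curves in $U$ are allowed.

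\begin{theorem}[=Theorem \ref{thm:divisor}]
If $U$ has no ruled divisor, then the interior of some cover is, outside a closed subset of codimension at least two, a principal $(\C^*)^r$-bundle over a projective manifold with trivial canonical bundle and with no uniruled divisor.
\end{theorem}

For the pairs that occur in mirror constructions, only toric varieties remain as exceptions.

\begin{theorem}[=Theorem \ref{thm:toric}]\label{intro:toric}
Let $(X,D)$ be a log Calabi--Yau pair. Suppose that $X$ is rationally connected, or that the boundary is maximal, or that $U$ is affine. Then the following are equivalent:
\begin{enumerate}
\item $X$ is a toric variety and $D$ is its toric boundary;
\item $(X,D)$ has no $\A^1$-curve;
\item $U$ has no ruled divisor.
\end{enumerate}
\end{theorem}

Other characterizations of toric pairs and toric bundles assume that the logarithmic tangent bundle is trivial \cite{Winkelmann} or numerically flat \cite{DLB}, or that $D$ has many components \cite{BMSZ}. Theorem \ref{intro:toric} has a counterpart for degenerations of compact Calabi--Yau manifolds.

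\begin{theorem}[=Theorem \ref{thm:degeneration}]
In a maximal projective Kulikov degeneration, either some component of the central fiber carries an $\A^1$-curve, or the general fiber is a finite \'etale quotient of an abelian variety.
\end{theorem}

The proof has three steps. First, if there is no $\A^1$-curve, then the points where a minimal rational curve meets $D$ can be moved to any configuration other than a single point. This gives finitely many maps $\C^*\to U$ through each point of $U$. Second, their tangent vectors form a multivalued logarithmic vector field without poles. Semistability of the logarithmic tangent bundle makes it single valued on a cover, where it generates a $\C^*$-action. Third, this action presents the interior as a torus bundle over a boundary stratum, and we use induction.

Several ingredients come from earlier work. The positivity of the cotangent line on a family of minimal rational curves is a form of Mori's bend-and-break, see Kebekus \cite{Kebekus}. The relation between this line bundle and the positions of contact points appears in work of Gathmann \cite{Gathmann} and Mandel \cite{Mandel}. Multivalued vector fields coming from a finite morphism were used by Hwang--Mok \cite{HM}. The descent to a cover is an algebraic form of the Bochner principle, and it rests on a theorem of Campana--P\u{a}un \cite{CP} and Guenancia \cite{Guenancia}.

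The results have three limitations. They say nothing when $D=0$. They concern actual curves, and we do not prove that the corresponding virtual counts are non-zero. Finally, we treat smooth pairs only, and not orbifolds.

Section \ref{sec:pairs} fixes the notation and proves the descent statement for vector fields. Section \ref{sec:actions} describes log Calabi--Yau pairs with a $\C^*$-action, and Section \ref{sec:construction} constructs such actions from rational curves. The classification is proved in Section \ref{sec:existence}. Section \ref{sec:applications} applies it to the pairs and degenerations used in mirror symmetry.

\section{Log Calabi--Yau pairs}\label{sec:pairs}

\subsection{Definition}

Let $(X,D)$ be a log Calabi--Yau pair of dimension $n$, and write $D=\sum_i D_i$ with $D_i$ smooth and irreducible. We fix a generator $\Omega$ of $\Omega^n_X(\log D)$ and an ample divisor $H$. Degrees of curves and sheaves are taken with respect to $H$. If $K_X+D$ is only numerically trivial, then it is torsion \cite{Gongyo}, so our results apply to a finite \'etale cover.

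A \emph{stratum} is either $X$ or a connected component of an intersection of some of the $D_i$. For a stratum $F$, let $D_F$ be the divisor cut out on $F$ by the components of $D$ that do not contain $F$. By adjunction $(F,D_F)$ is a log Calabi--Yau pair. We write $F^\circ$ for its interior. The stratum is \emph{minimal} if $D_F=0$, and then its canonical bundle is trivial. All minimal strata have the same dimension \cite[Theorem 4.40]{Kollar13}, so their codimension is $r$. The number $r$ does not change under covers.

We use two standard facts about logarithmic forms \cite[\S 3.2]{Deligne}. For a smooth variety $V$, consider the $p$-forms on $V$ that extend with logarithmic poles to a simple normal crossing compactification. This space does not depend on the compactification, and it is preserved by pullback under morphisms of smooth varieties. It also embeds in $H^p(V,\C)$.

\subsection{Rational curves and contact points}

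A \emph{rational curve} is a non-constant morphism $f:\PP^1\to X$. If its image meets $U$, the points of the finite set $f^{-1}(D)$ are its \emph{contact points}. An $\A^1$-curve is thus a rational curve with exactly one contact point.

\begin{definition}
Let $\Sigma(U)$ be the set of points of $U$ that lie on a rational curve with at most one contact point. Equivalently, it is the union of the images of the non-constant morphisms $\A^1\to U$. Let $\Sigma_k(U)$ be the subset obtained from curves of degree at most $k$. A prime divisor $S\subset U$ is \emph{ruled} if $\Sigma(U)$ contains a dense open subset of $S$.
\end{definition}

\begin{lemma}\label{lem:sigma}
Each $\Sigma_k(U)$ is constructible and is not dense in $U$. The set $\Sigma(U)$ contains no non-empty open subset of $U$. If $U$ has no ruled divisor, then the closure of each $\Sigma_k(U)$, and every closed subset of $U$ contained in $\Sigma(U)$, has codimension at least two.
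\end{lemma}

\begin{proof}
Constructibility holds because maps of bounded degree form a scheme of finite type. Suppose that $\Sigma_k(U)$ is dense. Then there are a smooth variety $T$ of dimension $n-1$ and a dominant morphism $\Phi:\PP^1\times T\to X$ with $\Phi^{-1}(D)\subset\{\infty\}\times T$. The form $\Phi^*\Omega$ is a non-zero section of $K_{\PP^1\times T}+\{\infty\}\times T$. This line bundle has degree $-1$ on the fibers over $T$, a contradiction. The other statements follow, because an irreducible complex variety is not a countable union of proper closed subsets.
\end{proof}

The same countability argument shows that a ruled divisor is dominated by an irreducible family of rational curves with at most one contact point.

\begin{lemma}\label{lem:lift}
\begin{enumerate}
\item Let $(X',D')$ be a cover with interior $U'$. It has an $\A^1$-curve if and only if $(X,D)$ has one, and $\Sigma(U')$ is the preimage of $\Sigma(U)$.
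\item Let $P\subset U$ be an open subset that is a principal torus bundle over the interior $F^\circ$ of a log Calabi--Yau pair $(F,D_F)$. Then the preimage of $\Sigma(F^\circ)$ lies in $\Sigma(U)$. If $P=U$ and $(F,D_F)$ has an $\A^1$-curve, then so does $(X,D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $\PP^1$ is simply connected. Torus bundles on $\A^1$ are trivial, so a morphism $\A^1\to F^\circ$ lifts to $P$ through any prescribed point over its image. If the morphism does not extend to $\PP^1\to F^\circ$, then the lift does not extend to $\PP^1\to P$. This proves (2).
\end{proof}

\subsection{Logarithmic vector fields on finite covers}

\begin{theorem}[\cite{CP}, \cite{Guenancia}]\label{thm:semistable}
For a log Calabi--Yau pair, every subsheaf of $T_X(-\log D)$ has degree at most zero. In other words, this bundle is slope semistable of degree zero.
\end{theorem}

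\begin{proposition}\label{prop:descent}
Let $p:Z\to X$ be a finite Galois morphism from a normal variety, and let $s$ be a global section of $p^*T_X(-\log D)$. Then $p$ factors through a cover $(X',D')$, and $s$ is the pullback of a section of $T_{X'}(-\log D')$.
\end{proposition}

\begin{proof}
Put $E=p^*T_X(-\log D)$ and $W=H^0(Z,E)$. The bundle $E$ is semistable of degree zero with respect to $p^*H$, by Theorem \ref{thm:semistable} and \cite[Lemma 3.2.2]{HL}.

We claim that a non-zero element of $W$ does not vanish along any prime divisor. Choose a maximal set $s_1,\dots,s_k\in W$ that is linearly independent over $\C(Z)$, and let $\mathcal F\subset E$ be the saturation of the subsheaf it generates. Outside a subset of codimension two, $Z$ is smooth and $\mathcal F$ is a subbundle. The divisor of the section $s_1\wedge\dots\wedge s_k$ of $\det\mathcal F$ is effective and has degree $\deg\mathcal F\leq 0$, so it is zero. Hence the $s_j$ form a frame of $\mathcal F$ outside codimension two. Every element of $W$ is a section of $\mathcal F$. Its coefficients in this frame are regular outside codimension two, so they are constant. This proves the claim.

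Let $G$ be the Galois group and $N$ the kernel of its action on $W$. If $g\in G$ fixes a prime divisor pointwise and $w\in W$, then $g^*w-w$ vanishes along that divisor. By the claim, $g\in N$. Thus $N$ contains the inertia group of every prime divisor, and $X'=Z/N\to X$ is unramified in codimension one. It is \'etale by purity of the branch locus. The section $s$ is $N$-invariant, so it descends to $X'$.
\end{proof}

\section{Preliminaries on \texorpdfstring{$\C^*$}{C*}-actions}\label{sec:actions}

An action of $\C^*$ on $(X,D)$ means an algebraic action on $X$ that preserves $D$. We recall the theorem of Bia\l ynicki-Birula \cite{BB}. For a fixed point $y$, the set
\[
A_y=\{x\in X:\lim_{t\to 0}t\cdot x=y\}
\]
is equivariantly isomorphic to the positive weight part of $T_yX$. There is exactly one component $F$ of the fixed locus at which no weight is negative, called the \emph{source}. The set $X^+=\bigcup_{y\in F}A_y$ is open and dense, and the limit map $\pi:X^+\to F$ is a Zariski locally trivial bundle of affine spaces.

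\begin{proposition}\label{prop:action}
Suppose that $\C^*$ acts non-trivially on a log Calabi--Yau pair $(X,D)$.
\begin{enumerate}
\item The source $F$ is a stratum of codimension $k\geq 1$.
\item The map $\pi$ makes $X^+\cap U$ a principal $(\C^*)^k$-bundle over $F^\circ$.
\item The set $U\setminus X^+$ is contained in $\Sigma(U)$.
\item For every cover $F'\to F$ there is a cover $X'\to X$ whose restriction to $X^+$ is $X^+\times_FF'$.
\end{enumerate}
\end{proposition}

\begin{proof}
The form $\Omega$ is invariant, because logarithmic $n$-forms embed in $H^n(U,\C)$ and $\C^*$ is connected. Each $D_i$ is invariant as well.

Let $y$ be a fixed point. On an invariant affine neighborhood of $y$ \cite{Sumihiro}, choose eigenfunctions $z_i,w_j$ that form a system of local parameters at $y$, where the $z_i$ are local equations of the components $D_i$ through $y$. Let $a_i,b_j$ be the corresponding weights of $T_yX$. Near $y$, the form $\Omega$ is a unit times $\bigwedge_i d\log z_i\wedge\bigwedge_j dw_j$. Its invariance gives
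\begin{equation}\label{eq:weights}
\sum_j b_j=0.
\end{equation}

A closed invariant subset that does not contain $y$ is disjoint from $A_y$. Therefore $D\cap A_y$ is defined by $\prod_i z_i=0$. The parameters of weight at most zero vanish on $A_y$. Those of positive weight are coordinates on the affine space $A_y$, by the graded Nakayama lemma. So $A_y\cap U$ is empty unless all the $a_i$ are positive, and in that case
\begin{equation}\label{eq:cell}
A_y\cap U\cong(\C^*)^{\#\{i\,:\,y\in D_i\}}\times\A^{\#\{j\,:\,b_j>0\}}.
\end{equation}

If $y\in F$, then no weight is negative, and (\ref{eq:weights}) gives $b_j=0$ for all $j$. Thus $F$ is defined near $y$ by the $z_i$ with $a_i>0$. This proves (1). Let $I$ be the set of $i$ with $F\subset D_i$. For $y\in F$, the fiber $A_y$ has coordinates $(z_i)_{i\in I}$, and it meets $U$ exactly when $y\in F^\circ$.

Put $N_i=\cO(D_i)|_F$. Since $\pi$ is a bundle of affine spaces, we have $\cO(D_i)|_{X^+}\cong\pi^*N_i$. The canonical sections of these line bundles define a morphism $X^+\to\bigoplus_{i\in I}N_i$ over $F$. On $A_y$ its $i$-th component has the same divisor as $z_i$, so it is a non-zero constant multiple of $z_i$. The morphism is therefore an isomorphism. It identifies $X^+\cap U$ with the locus over $F^\circ$ where all the components are non-zero. This proves (2).

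Let $x\in U\setminus X^+$ and $y=\lim_{t\to 0}t\cdot x$. Some weight at $y$ is negative, and all the $a_i$ are positive because $A_y$ meets $U$. Hence some $b_j$ is negative, and by (\ref{eq:weights}) another is positive. Now (\ref{eq:cell}) gives (3).

For (4), resolve the rational map $\pi$ by a smooth projective variety $\widetilde X\to X$ that is an isomorphism over $X^+$. The pullback of $F'$ to $\widetilde X$ descends to $X$, since $\pi_1(\widetilde X)=\pi_1(X)$.
\end{proof}

The next lemma is the induction step in the classification.

\begin{lemma}\label{lem:tower}
In the situation of Proposition \ref{prop:action}, let $F'$ be a cover of $F$ and $Y$ a minimal stratum of $F'$. Let $Q$ be an open subset of the interior of $F'$ that is a principal torus bundle over $Y$. Let $X'$ be the corresponding cover of $X$. Then $Y$ is a minimal stratum of $(X',D')$, and the open subset
\[
P=(X^+\cap U)\times_F Q\subset U'
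\]
is a principal $(\C^*)^r$-bundle over $Y$.
\end{lemma}

\begin{proof}
The preimage of $F$ in $X'$ is $F'$, so $Y$ is a minimal stratum and has codimension $r$. The variety $Q$ is open in a vector bundle over $Y$, so every line bundle on $Q$ is pulled back from $Y$. Hence the torus bundle $P\to Q$ is pulled back from $Y$, and $P$ is the fiber product of two principal torus bundles over $Y$.
\end{proof}

\section{Construction of \texorpdfstring{$\C^*$}{C*}-actions}\label{sec:construction}

\subsection{The configuration of contact points}

For $\beta\in H_2(X,\mathbb Z)$ and $x\in X$, let $K(x,\beta)$ be the fiber over $x$ of the evaluation map
\[
\ev:\overline M_{0,1}(X,\beta)\to X,
\]
with its reduced structure. We refer to \cite{FP} for stable maps.

\begin{definition}
The class $\beta$ is \emph{tame} at $x\in U$ if every stable map in $K(x,\beta)$ has domain $\PP^1$, is birational onto its image, and has at least two contact points.
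\end{definition}

\begin{proposition}\label{prop:configuration}
Suppose that $\beta$ is tame at $x\in U$ and that $K(x,\beta)$ is not empty.
\begin{enumerate}
\item The map $\ev:\overline M_{0,1}(X,\beta)\to X$ is surjective.
\item The maps in $K(x,\beta)$ with exactly two contact points form a finite non-empty set.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $K=K(x,\beta)$. The maps in $K$ have no automorphisms. So $K$ is a projective scheme, and it carries a universal $\PP^1$-bundle $\mathcal C\to K$ with a section $\sigma$ and a morphism $\Phi:\mathcal C\to X$ that sends $\sigma$ to $x$. Put $d_i=D_i\cdot\beta$ and $d=\sum_i d_i=-K_X\cdot\beta$. Tameness gives $d\geq 2$.

Let $L$ be the cotangent line bundle along $\sigma$. The vector fields on a fiber of $\mathcal C$ that vanish twice at $\sigma$ form the corresponding fiber of $L$, and they act by translations on the complement of $\sigma$. Thus $\mathcal C\setminus\sigma$ is a torsor under $L$. Since $x\notin D$, each $\Phi^*D_i$ is a relative effective divisor of degree $d_i$ that is disjoint from $\sigma$. The barycenter of $\Phi^*D$ is a section of the torsor, and we use it to identify $\mathcal C\setminus\sigma$ with $L$. Then $\Phi^*D_i$ is the zero scheme of a monic polynomial
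\[
z^{d_i}+c_{i,1}z^{d_i-1}+\dots+c_{i,d_i},\qquad c_{i,k}\in H^0(K,L^{k}),\qquad \sum_i c_{i,1}=0.
\]
A common zero of the $c_{i,k}$ would be a map with only one contact point. So these sections define a morphism
\[
\delta:K\to\mathbf P:=\operatorname{Proj}\Big(\C[c_{i,k}]\big/\big(\textstyle\sum_i c_{i,1}\big)\Big),\qquad \deg c_{i,k}=k.
\]
The target is a weighted projective space of dimension $d-2$. Its points are the tuples of effective divisors of degrees $d_i$ on $\A^1$, not all supported at one point, up to affine transformations. A positive power of $L$ is pulled back from $\mathbf P$.

We claim that $\delta$ is finite. Let $B$ be the normalization of an irreducible curve in $K$, and let $\mathcal C_B$ be the ruled surface over it. A curve in $X$ has finitely many branches at $x$, so it is the image of only finitely many maps in $K$. Hence $\Phi(\mathcal C_B)$ is a surface and $(\Phi^*H)^2>0$ on $\mathcal C_B$. Since $\Phi^*H\cdot\sigma=0$, the Hodge index theorem gives $\deg L|_B=-\sigma^2>0$. So $\delta$ contracts no curve, which proves the claim. In particular $\dim K\leq d-2$.

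Let $W$ be an irreducible component of $\overline M_{0,1}(X,\beta)$ that meets $K$. Deformation theory gives $\dim W\geq n+d-2$, see \cite[II.1]{Kollar96}. Therefore
\[
d-2\geq\dim K\geq\dim W-\dim\ev(W)\geq d-2+\big(n-\dim\ev(W)\big).
\]
It follows that $\ev(W)=X$, which is (1). It also follows that $\dim K=d-2$, so the finite morphism $\delta$ is surjective. The configurations supported at exactly two points form a finite non-empty subset of $\mathbf P$. This proves (2).
\end{proof}

\subsection{Curves with two contact points}

For the rest of this section we fix a non-empty open subset $V\subset U$ and a class $\beta$ that satisfy the following condition:
\begin{equation}\label{eq:hypothesis}
\begin{gathered}
\beta\text{ is tame at every point of }V,\\
\text{and }K(x,\beta)\neq\emptyset\text{ for some }x\in V.
\end{gathered}
\end{equation}
Consider the set
\[
\mathcal M=\{f:\PP^1\to X\ :\ f_*[\PP^1]=\beta,\ f(1)\in V,\ f^{-1}(D)=\{0,\infty\}\}.
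\]
It is locally closed in $\Hom(\PP^1,X)$, and we give it the reduced structure.

\begin{proposition}\label{prop:finite}
The morphism $e:\mathcal M\to V$, $f\mapsto f(1)$, is finite and surjective.
\end{proposition}

\begin{proof}
A point of $e^{-1}(x)$ is a map in $K(x,\beta)$ with exactly two contact points, together with an ordering of these points. By Proposition \ref{prop:configuration}, all fibers of $e$ are finite and non-empty.

It remains to check that $e$ is proper. Let $B$ be a smooth curve, let $b\in B$, and let $B\setminus\{b\}\to\mathcal M$ be a morphism whose composite with $e$ extends to $B\to V$. Regard it as a family of stable maps with the single marking $1$. After a finite base change, it extends to a family $\Phi:\mathcal C\to X$ over $B$ with marking $\sigma$. By tameness the fiber over $b$ is $\PP^1$, so $\mathcal C$ is a $\PP^1$-bundle.

The divisor $\Phi^*D$ is disjoint from $\sigma$, so it contains no fiber. Its support is therefore the union of the closures $\sigma_0$ and $\sigma_\infty$ of the sections $0$ and $\infty$. The fiber over $b$ has at least two contact points, so $\sigma_0$ and $\sigma_\infty$ are disjoint. The three disjoint sections $\sigma_0,\sigma,\sigma_\infty$ trivialize $\mathcal C$, and we obtain an extension $B\to\mathcal M$.
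\end{proof}

\subsection{The vector field}

Choose an irreducible component $M$ of $\mathcal M$ that maps onto $V$. With $t$ the coordinate on $\PP^1$, the formula
\[
\xi(f)=t\partial_tf\big|_{t=1}\in T_{f(1)}X
\]
defines a regular section $\xi$ of $e^*T_V$ on $M$. Let $p_M:X_M\to X$ be the normalization of $X$ in the field $\C(M)$.

\begin{lemma}\label{lem:regular}
If $U\setminus V$ has codimension at least two, then $\xi$ extends to a global section of $p_M^*T_X(-\log D)$.
\end{lemma}

\begin{proof}
Since $X_M$ is normal, it is enough to prove regularity at the generic point of each prime divisor $\Gamma\subset X_M$. By Proposition \ref{prop:finite}, $p_M^{-1}(V)$ is the normalization of $M$, and $\xi$ is regular there. So we may assume that $\Gamma$ lies over a component of $D$.

Let $M^\circ$ be the smooth locus of $M$. Choose a simple normal crossing compactification $(\overline M,B)$ of $M^\circ$ on which $e$ extends to a morphism $\bar e:\overline M\to X$. The birational morphism $\overline M\to X_M$ is an isomorphism over the generic point of $\Gamma$, so we may regard $\Gamma$ as a component of $B$.

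The universal map restricts to a morphism $\C^*\times M^\circ\to U$. The pullback of $\Omega$ under it is a logarithmic form on $\PP^1\times\overline M$. Contracting with $t\partial_t$ and restricting to $t=1$, we obtain
\[
\eta\in H^0\big(\overline M,\Omega^{n-1}_{\overline M}(\log B)\big).
\]
On $M^\circ$ the form $\eta$ is the image of $\iota_\xi\Omega$ under the natural map
\[
\bar e^*\Omega^{n-1}_X(\log D)\to\Omega^{n-1}_{\overline M}(\log B).
\]
At a general point of $\Gamma$ the morphism $\bar e$ has the local form $(u,w)\mapsto(u^k,w)$, where the first coordinate defines the boundary on each side. So the natural map is an isomorphism there, and $\iota_\xi\Omega$ is regular along $\Gamma$. Contraction with $\Omega$ is an isomorphism $T_X(-\log D)\to\Omega^{n-1}_X(\log D)$. Hence $\xi$ is regular along $\Gamma$.
\end{proof}

\begin{theorem}\label{thm:action}
Suppose that (\ref{eq:hypothesis}) holds and that $U\setminus V$ has codimension at least two. Then some cover $(X',D')$ admits a non-trivial $\C^*$-action for which $(X')^+$ contains the preimage of $V$.
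\end{theorem}

\begin{proof}
Let $p:Z\to X$ be the normalization of $X$ in a Galois closure of $\C(M)$. By Lemma \ref{lem:regular} and Proposition \ref{prop:descent}, $p$ factors through a morphism $q:Z\to X'$ to a cover, and $\xi$ descends to a logarithmic vector field $\xi'$ on $(X',D')$.

Put $Z_V=p^{-1}(V)$. This variety maps to $M$, and we write $f_z$ for the image of $z$. Since $\PP^1$ is simply connected, the family $(f_z)$ lifts uniquely to a morphism
\[
\Phi:\PP^1\times Z_V\to X'\qquad\text{with}\qquad\Phi(1,z)=q(z).
\]
We claim that
\begin{equation}\label{eq:flow}
t\partial_t\Phi(t,z)=\xi'\big(\Phi(t,z)\big)\qquad\text{on }\C^*\times Z_V.
\end{equation}

Near a general point $z_0$, the maps from $Z_V$ to $\mathcal M$, to $X'$ and to $X$ are all local biholomorphisms. Let $(t,z)$ be close to $(1,z_0)$. The reparametrized curve $u\mapsto f_z(tu)$ is a point of $\mathcal M$ close to $f_{z_0}$, so it equals $f_{z_1}$ for a unique $z_1$ close to $z_0$. Then $p(z_1)=f_z(t)$, and hence $q(z_1)=\Phi(t,z)$. The vector $\xi'(q(z_1))$ projects to $\xi(f_{z_1})=t\partial_tf_z(t)$. This proves (\ref{eq:flow}) near $(1,z_0)$, and therefore everywhere.

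Let $\varphi_s$, for $s\in\C$, be the flow of $\xi'$ on the compact manifold $X'$. It preserves $D'$. By (\ref{eq:flow}) we have $\varphi_s(q(z))=\Phi(e^s,z)$. So the flow is non-trivial, and $\varphi_{2\pi i}$ is the identity. We obtain a holomorphic homomorphism $\C^*\to\operatorname{Aut}^0(X')$, whose image fixes the point $\Phi(0,z_0)$. The stabilizer of a point in $\operatorname{Aut}^0(X')$ acts faithfully on a jet space of high order, so it is a linear algebraic group. A holomorphic homomorphism from $\C^*$ to such a group is algebraic.

Finally, $z\mapsto\Phi(0,z)=\lim_{t\to 0}t\cdot q(z)$ maps the connected variety $Z_V$ into one component of the fixed locus. Since $q(Z_V)$ is dense in $X'$, this component is the source.
\end{proof}

\section{Existence of \texorpdfstring{$\A^1$}{A1}-curves}\label{sec:existence}

If $D\neq 0$, then $K_X\cdot H^{n-1}<0$, so $X$ is uniruled by Miyaoka--Mori \cite{MiyaokaMori}. We will also use the following observation. A one-pointed stable map of genus zero with exactly one non-contracted component has an irreducible domain, because a contracted tree attached to that component would be unstable.

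\subsection{Curves of least degree}

Assume that $D\neq0$. A free rational curve through a general point has $D$-degree at least two, so there are rational curves that meet both $U$ and $D$.

\begin{lemma}\label{lem:minimal}
Let $\beta$ be the class of a rational curve that has least degree among those meeting both $U$ and $D$. If $\beta$ is not the class of an $\A^1$-curve, then (\ref{eq:hypothesis}) holds with $V=U$.
\end{lemma}

\begin{proof}
Consider a stable map in $K(x,\beta)$ with $x\in U$. Its image is connected and contains $x$, and it meets $D$ because $D\cdot\beta>0$. Follow a chain of components of the image from $x$ to $D$. The first one that meets $D$ also meets $U$, so its degree is at least $H\cdot\beta$. Hence the stable map has a single non-contracted component, which is birational onto its image, and the domain is $\PP^1$. There is at least one contact point, and by assumption there is not exactly one. So $\beta$ is tame at $x$. The given curve shows that some $K(x,\beta)$ is non-empty.
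\end{proof}

Lemma \ref{lem:minimal} and Theorem \ref{thm:action} give the following result.

\begin{theorem}\label{thm:minimal}
Suppose that $D\neq 0$ and that no cover of $(X,D)$ admits a non-trivial $\C^*$-action. If a rational curve has least degree among those meeting both $U$ and $D$, then its class is represented by an $\A^1$-curve.\qed
\end{theorem}

\subsection{Classification}

\begin{theorem}\label{thm:classification}
A log Calabi--Yau pair has no $\A^1$-curve if and only if it has a cover whose interior is a principal $(\C^*)^r$-bundle $P\to Y$, where $Y$ is a projective manifold with trivial canonical bundle and $g^*P$ is trivial for every morphism $g:\PP^1\to Y$. One can take $Y$ to be a minimal stratum of the cover.
\end{theorem}

\begin{proof}
Suppose that there is no $\A^1$-curve. We construct $P\to Y$ by induction on $n$. If $D=0$, take $P=Y=X$. Otherwise apply Lemma \ref{lem:minimal} and Theorem \ref{thm:action}. After passing to a cover, we have a non-trivial $\C^*$-action with $U\subset X^+$. By Proposition \ref{prop:action}, $U$ is a principal torus bundle over the interior of a stratum $F$ of smaller dimension. By Lemma \ref{lem:lift}, $(F,D_F)$ has no $\A^1$-curve. The induction hypothesis and Lemma \ref{lem:tower} now give a cover whose interior is a principal $(\C^*)^r$-bundle $P$ over a minimal stratum $Y$.

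By Lemma \ref{lem:lift}(1), it remains to show that a pair with interior $P$ has no $\A^1$-curve exactly when all the bundles $g^*P$ are trivial. If some $g^*P$ is non-trivial, then a section over $\A^1$ does not extend to $\PP^1$, so it defines an $\A^1$-curve. Conversely, assume that all $g^*P$ are trivial, and let $\A^1\to P$ be a morphism. Its projection to $Y$ extends to some $g:\PP^1\to Y$. In a trivialization of $g^*P$ the morphism is given by a map $\A^1\to(\C^*)^r$, which is constant. So it extends to $\PP^1\to P$ and has no contact point.
\end{proof}

\begin{corollary}
A log Calabi--Yau pair with $D\neq0$ has an $\A^1$-curve in each of the following cases:
\begin{enumerate}
\item the topological Euler characteristic of $U$ is non-zero;
\item $X$ is simply connected and $D$ is irreducible.
\end{enumerate}
\end{corollary}

\begin{proof}
A torus bundle of positive rank has Euler characteristic zero, which gives (1). In case (2) the pair has no non-trivial cover. If it had a non-trivial $\C^*$-action, then by Proposition \ref{prop:action}(1) the divisor $D$ would be the source of both the action and its inverse, which is impossible. So Theorem \ref{thm:minimal} applies.
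\end{proof}

\subsection{Ruled divisors}

\begin{theorem}\label{thm:divisor}
Suppose that $U$ has no ruled divisor. Then there are a cover $(X',D')$, a minimal stratum $Y$ of it, and an open subset $P\subset U'$ that is a principal $(\C^*)^r$-bundle over $Y$, such that $U'\setminus P\subset\Sigma(U')$. The complement $U'\setminus P$ has codimension at least two, and $Y$ has no uniruled divisor.
\end{theorem}

\begin{proof}
The last sentence follows from the first by Lemmas \ref{lem:sigma} and \ref{lem:lift}. We prove the first by induction on $n$. If $D=0$, take $P=Y=X$. Assume that $D\neq 0$.

For $x\in X$, let $m(x)$ be the least degree of a rational curve through $x$. The sets $\{m\leq k\}$ are closed, because the spaces of stable maps are proper. Since $X$ is uniruled, one of them equals $X$. Let $\mu$ be the maximum of $m$, and put
\[
V=U\setminus\overline{\Sigma_\mu(U)}.
\]
By Lemma \ref{lem:sigma}, $U\setminus V$ has codimension at least two.

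Let $x\in V$, and let $\beta$ be any class of degree $m(x)$. A stable map in $K(x,\beta)$ has a non-contracted component whose image contains $x$, and this image has degree at least $m(x)$. So the domain is $\PP^1$ and the map is birational onto its image. It has at least two contact points because $x\notin\Sigma_\mu(U)$. Thus $\beta$ is tame at $x$.

Take for $\beta$ the class of a rational curve of degree $m(x)$ through $x$. By Proposition \ref{prop:configuration}(1), we have $m\leq m(x)$ on all of $X$. Hence $m=\mu$ on $V$. The previous paragraph now shows that this $\beta$ is tame at every point of $V$, so (\ref{eq:hypothesis}) holds.

By Theorem \ref{thm:action}, after passing to a cover we have a non-trivial $\C^*$-action. Let $F$ be its source. By Proposition \ref{prop:action}(2) and Lemma \ref{lem:lift}, $F^\circ$ has no ruled divisor. The induction hypothesis gives a cover $F'$ and an open subset $Q$ of its interior, and Lemma \ref{lem:tower} gives $X'$ and $P$. A point of $U'\setminus P$ lies either over $U\setminus X^+$ or over the complement of $Q$ in the interior of $F'$. In both cases it belongs to $\Sigma(U')$, by Proposition \ref{prop:action}(3) and Lemma \ref{lem:lift}.
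\end{proof}

\section{Pairs and degenerations in mirror constructions}\label{sec:applications}

\subsection{Toric pairs}

\begin{theorem}\label{thm:toric}
Let $(X,D)$ be a log Calabi--Yau pair. Suppose that $X$ is rationally connected, or that the boundary is maximal, or that $U$ is affine. Then the following are equivalent:
\begin{enumerate}
\item $X$ is a toric variety and $D$ is its toric boundary;
\item $(X,D)$ has no $\A^1$-curve;
\item $U$ has no ruled divisor.
\end{enumerate}
\end{theorem}

\begin{proof}
Every morphism from $\A^1$ to a torus is constant, so (1) implies (2) and (3). Assume (2) or (3). By Theorem \ref{thm:classification} or Theorem \ref{thm:divisor}, there are a cover $(X',D')$ and an open subset $P\subset U'$, with complement of codimension at least two, that is a principal bundle under $T=(\C^*)^r$ over a minimal stratum $Y$.

We first show that $Y$ is a point. This is clear if the boundary is maximal. If $X$ is rationally connected, then it is simply connected, so $X'=X$. Then $Y$ is rationally connected and has trivial canonical bundle, so it is a point.

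Suppose that $U$ is affine. Then $U'$ is affine and $\cO(U')=\cO(P)$, so $T$ acts on $U'$. The ring of invariants is $\cO(Y)=\C$, so there is exactly one closed orbit. If $\dim Y>0$, the orbit of a general point $x$ is not closed. By the Hilbert--Mumford criterion, there is a one-parameter subgroup $\lambda$ such that $\lim_{t\to 0}\lambda(t)x$ exists in $U'$ and lies outside this orbit. Then $x\in\Sigma(U')$, contrary to Lemma \ref{lem:sigma}.

In all three cases we have $P\cong(\C^*)^n$. The complement of a dense affine open subset of a variety has pure codimension one, so $U'=P$. Let $t_1,\dots,t_n$ be the coordinates of $P$. The forms $d\log t_i$ are sections of $\Omega^1_{X'}(\log D')$. Their wedge product is a non-zero section of a trivial line bundle, so they form a frame. The dual vector fields $t_i\partial_{t_i}$ therefore extend to $X'$, and their flows extend the action of $T$ on itself. The extended action is holomorphic and rational, hence algebraic. So $(X',D')$ is a toric pair. Finally,
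\[
1=\chi(\cO_{X'})=\deg(X'/X)\,\chi(\cO_X),
\]
and hence $X'=X$.
\end{proof}

\begin{remark}
An affine variety contains no complete curve. So if $U$ is affine and the pair is not toric, then $\A^1$-curves cover a divisor of $U$. By Lemma \ref{lem:sigma} no family of them can cover more.
\end{remark}

\subsection{Maximal degenerations}

A \emph{projective Kulikov degeneration} is a projective morphism $\mathcal Y\to\Delta$ with connected fibers, from a complex manifold with trivial canonical bundle to a disk, which is smooth over $\Delta\setminus\{0\}$ and whose central fiber $\bigcup_iX_i$ is a reduced simple normal crossing divisor. Let $\partial X_i$ be the intersection of $X_i$ with the other components. By adjunction $(X_i,\partial X_i)$ is a log Calabi--Yau pair. If the fibers have dimension $n$, the degeneration is \emph{maximal} when some $n+1$ components have a common point.

\begin{theorem}\label{thm:degeneration}
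In a maximal projective Kulikov degeneration, either some $(X_i,\partial X_i)$ has an $\A^1$-curve, or the general fiber is a finite \'etale quotient of an abelian variety.
\end{theorem}

\begin{proof}
We may assume that $n\geq 2$. Suppose that no component has an $\A^1$-curve. At least one component has maximal boundary, and every such component is toric by Theorem \ref{thm:toric}. Each boundary divisor of a toric component contains a torus fixed point, at which $n+1$ components meet. So the adjacent components also have maximal boundary. Since the central fiber is connected, all its components are toric.

The relative logarithmic tangent bundle of $\mathcal Y\to\Delta$ restricts to $T_{Y_t}$ on a smooth fiber $Y_t$, and to the trivial bundle $T_{X_i}(-\log\partial X_i)$ on $X_i$. For a relatively ample class $H$ we obtain
\[
\int_{Y_t}c_2(Y_t)H^{n-2}=\sum_i\int_{X_i}c_2\big(T_{X_i}(-\log\partial X_i)\big)H^{n-2}=0.
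\]
By Yau's theorem \cite{Yau}, $Y_t$ has a Ricci-flat K\"ahler metric in the class $H$. The integral on the left is a positive multiple of the squared $L^2$-norm of its curvature. So the metric is flat, and by Bieberbach's theorem $Y_t$ has a finite \'etale cover that is an abelian variety.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} H.~Arg\"uz, M.~Gross, \emph{The higher-dimensional tropical vertex}, Geom. Topol. 26 (2022).

\bibitem{Auroux} D.~Auroux, \emph{Mirror symmetry and T-duality in the complement of an anticanonical divisor}, J. G\"okova Geom. Topol. 1 (2007).

\bibitem{BB} A.~Bia\l ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. 98 (1973).

\bibitem{BMSZ} M.~Brown, J.~McKernan, R.~Svaldi, H.~Zong, \emph{A geometric characterization of toric varieties}, Duke Math. J. 167 (2018).

\bibitem{Budur} N.~Budur, \emph{Loops and mirrors}, arXiv:2611.14110.

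\bibitem{CP} F.~Campana, M.~P\u{a}un, \emph{Orbifold generic semi-positivity: an application to families of canonically polarized manifolds}, Ann. Inst. Fourier 65 (2015).

\bibitem{CCLT} K.~Chan, C.-H.~Cho, S.-C.~Lau, H.-H.~Tseng, \emph{Gross fibrations, SYZ mirror symmetry, and open Gromov--Witten invariants for toric Calabi--Yau orbifolds}, J. Differential Geom. 103 (2016).

\bibitem{CLL} K.~Chan, S.-C.~Lau, N.~C.~Leung, \emph{SYZ mirror symmetry for toric Calabi--Yau manifolds}, J. Differential Geom. 90 (2012).

\bibitem{QCZ} Q.~Chen, Y.~Zhu, \emph{$\A^1$-curves on log smooth varieties}, J. Reine Angew. Math. 756 (2019).

\bibitem{XCZ} X.~Chen, Y.~Zhu, \emph{$\A^1$ curves on log K3 surfaces}, Adv. Math. 313 (2017).

\bibitem{Deligne} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem{DLB} S.~Druel, F.~Lo Bianco, \emph{Numerical characterization of some toric fiber bundles}, Math. Z. 300 (2022).

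\bibitem{FP} W.~Fulton, R.~Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Proc. Sympos. Pure Math. 62, Part 2 (1997).

\bibitem{vGS} M.~van Garrel, B.~Siebert, \emph{From wall structures to closed mirror symmetry. The case of $K_{\PP^2}$}, arXiv:2610.04252.

\bibitem{Gathmann} A.~Gathmann, \emph{Absolute and relative Gromov--Witten invariants of very ample hypersurfaces}, Duke Math. J. 115 (2002).

\bibitem{Gongyo} Y.~Gongyo, \emph{Abundance theorem for numerically trivial log canonical divisors of semi-log canonical pairs}, J. Algebraic Geom. 22 (2013).

\bibitem{GHK} M.~Gross, P.~Hacking, S.~Keel, \emph{Mirror symmetry for log Calabi--Yau surfaces I}, Publ. Math. IH\'ES 122 (2015).

\bibitem{GS} M.~Gross, B.~Siebert, \emph{The canonical wall structure and intrinsic mirror symmetry}, Invent. Math. 229 (2022).

\bibitem{Guenancia} H.~Guenancia, \emph{Semistability of the tangent sheaf of singular varieties}, Algebr. Geom. 3 (2016).

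\bibitem{HBW} D.~R.~Heath-Brown, P.~M.~H.~Wilson, \emph{Calabi--Yau threefolds with $\rho>13$}, Math. Ann. 294 (1992).

\bibitem{HL} D.~Huybrechts, M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{HM} J.-M.~Hwang, N.~Mok, \emph{Projective manifolds dominated by abelian varieties}, Math. Z. 238 (2001).

\bibitem{Kaloghiros} A.-S.~Kaloghiros, \emph{Some examples of Calabi--Yau pairs with maximal intersection and no toric model}, in: Birational geometry and moduli spaces, Springer, 2020.

\bibitem{Kebekus} S.~Kebekus, \emph{Families of singular rational curves}, J. Algebraic Geom. 11 (2002).

\bibitem{KM} S.~Keel, J.~McKernan, \emph{Rational curves on quasi-projective surfaces}, Mem. Amer. Math. Soc. 140 (1999).

\bibitem{KY} S.~Keel, T.~Y.~Yu, \emph{The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus}, Ann. of Math. 198 (2023).

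\bibitem{Kollar96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{Kollar13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem{LSWZ} Y.~Li, H.~Sun, Z.~Wang, X.~Zhou, \emph{Disc functionals and rational curves}, arXiv:2611.30833.

\bibitem{LZ} S.~S.~Y.~Lu, D.-Q.~Zhang, \emph{Positivity criteria for log canonical divisors and hyperbolicity}, J. Reine Angew. Math. 726 (2017).

\bibitem{Mandel} T.~Mandel, \emph{Fano mirror periods from the Frobenius structure conjecture}, arXiv:1903.12014.

\bibitem{MiyaokaMori} Y.~Miyaoka, S.~Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. 124 (1986).

\bibitem{Mori} S.~Mori, \emph{Threefolds whose canonical bundles are not numerically effective}, Ann. of Math. 116 (1982).

\bibitem{MoriMukai} S.~Mori, S.~Mukai, \emph{The uniruledness of the moduli space of curves of genus 11}, Lecture Notes in Math. 1016, Springer, 1983.

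\bibitem{SYZ} A.~Strominger, S.-T.~Yau, E.~Zaslow, \emph{Mirror symmetry is T-duality}, Nuclear Phys. B 479 (1996).

\bibitem{Sumihiro} H.~Sumihiro, \emph{Equivariant completion}, J. Math. Kyoto Univ. 14 (1974).

\bibitem{Svaldi} R.~Svaldi, \emph{Hyperbolicity for log canonical pairs and the cone theorem}, Selecta Math. 25 (2019).

\bibitem{Winkelmann} J.~Winkelmann, \emph{On manifolds with trivial logarithmic tangent bundle}, Osaka J. Math. 41 (2004).

\bibitem{Yau} S.-T.~Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I}, Comm. Pure Appl. Math. 31 (1978).

\bibitem{You} F.~You, \emph{Relative Gromov--Witten invariants and the enumerative meaning of mirror maps for toric Calabi--Yau orbifolds}, Trans. Amer. Math. Soc. 373 (2020).

\end{thebibliography}

\end{document}
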